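\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Up}{\Upsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
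\numberwithin{equation}{section}

\title[Factors and joinings beyond geometric finiteness]{Factors and joinings of horospherical actions in rank one, beyond geometric finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected simple Lie group of rank one with trivial center, and let $U$ be a horospherical subgroup. Let $\Gamma<G$ be a Zariski dense discrete subgroup with infinite covolume and finite Bowen--Margulis--Sullivan measure. We show that every ergodic $U$-joining of the Burger--Roblin measure of $\Gamma$ with a locally finite measure on the quotient of $G$ by an arbitrary discrete subgroup is a finite cover self-joining. This applies to all Zariski dense geometrically finite groups of infinite covolume, whatever their cusps and critical exponent.

The result holds for a larger class of groups of divergence type, which includes recurrent regular covers. For this class we also classify all $U$-equivariant maps whose values are finite sets. An example shows that divergence cannot be omitted.
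\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ratner showed that isomorphisms, factors and joinings of horocycle flows on finite volume quotients of $\PSL_2(\R)$ are algebraic \cite{Ra82a,Ra82b,Ra83}. These results later became part of her classification of finite unipotent-invariant measures \cite{Ra91}. For geometrically finite quotients of infinite volume, the measure classification of Burger, Roblin and Winter \cite{Bu,Ro,Wi} singles out the Burger--Roblin (BR) measure as the replacement for Haar measure. Rigidity of horospherical foliations in this setting was first studied by Flaminio and Spatzier \cite{FS}.

Mohammadi and Oh \cite{MO} classified the joinings of BR measures for Zariski dense geometrically finite subgroups of $\PSL_2(\R)$ and $\PSL_2(\mathbb C)$. Warren \cite{Wa} extended their theorem to $\SO(n,1)^\circ$ when the two groups are convex cocompact, or are geometrically finite with all cusps of rank $n-1$ and critical exponents above $n-\frac54$.

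Among geometrically infinite groups, Pan \cite{Pa} classified the joinings of Haar measures when one space is a $\Z$- or $\Z^2$-cover of a compact surface and the other is any quotient of $\PSL_2(\R)$.

We prove a joining classification that contains these three. Throughout, $G$ is the identity component of the isometry group of a rank one symmetric space $\HH$ of noncompact type. We write $A=\{a_t\}$ for the frame flow, $U$ for its stable horospherical subgroup, and $Z$ for the center of $U$. For real hyperbolic space, $Z=U$. Given discrete subgroups $\Gamma_1,\Gamma_2<G$, put
\[X_i=\Gamma_i\bs G,\qquad X=X_1\times X_2,\]
and let $\pi_i:X\to X_i$ be the projections. A non-elementary group of divergence type has a BR measure that is unique up to scale; see \S\ref{ss:BR}.

\begin{definition}\label{def:szd}
A Zariski dense discrete subgroup $\Gamma<G$ of divergence type is \emph{statistically Zariski dense} if for every $\eps>0$ there are $k\in\N$ and a compact set $\cC\subset G^k$ such that:
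\begin{itemize}
\item each tuple in $\cC$ generates a Zariski dense subgroup of $G$;
\item for BR-a.e.\ $x\in\Gamma\bs G$, the set $\{t\in\N:\Stab_G(xa_t)^k\cap\cC\neq\emptyset\}$ has lower density at least $1-\eps$.
\end{itemize}
\end{definition}

By Proposition \ref{prop:examples}, the following Zariski dense groups are examples:
\begin{itemize}
\item all groups with finite Bowen--Margulis--Sullivan (BMS) measure, hence all geometrically finite groups \cite{Su,CI};
\item their normal subgroups of divergence type, such as $\Z$- and $\Z^2$-covers of compact real hyperbolic manifolds of any dimension \cite{Re};
\item Fuchsian groups of divergence type whose surface is glued from pants with cuff lengths bounded away from $0$ and $\infty$.
\end{itemize}
Our standing assumption is that
\begin{center}
$\Gamma_2$ is of divergence type and statistically Zariski dense,\\ and $\Gamma_1$ is an arbitrary discrete subgroup.
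\end{center}
The BR measure of $X_2$ is denoted by $m$. We begin with factor rigidity.

\begin{theorem}\label{thm:factor}
Let $\Up$ be a measurable map from $X_2$ to the $\ell$-element subsets of $X_1$ that is $U$-equivariant $m$-almost everywhere. Then there are finite $\Gamma_2$-orbits $F_1,\dots,F_k\subset X_1$ and elements $z_1,\dots,z_k\in Z$ such that
\[\Up(\Gamma_2g)=F_1gz_1\cup\dots\cup F_kgz_k\quad\text{for $m$-a.e.\ }\Gamma_2g.\]
For $\ell=1$ this says that $\Up(\Gamma_2g)=\Gamma_1g_0gz$, where $z\in Z$ and $\Gamma_2\subset g_0^{-1}\Gamma_1g_0$.
\end{theorem}

The corresponding results in \cite{Wa} concern two geometrically finite subgroups of $\SO(n,1)^\circ$, and they have an additional ergodicity hypothesis when $\ell>1$.

The next definitions follow \cite{MO}. Let $\Delta$ be the diagonal embedding of $G$ in $G\times G$.

\begin{definition}
Let $m_1$ be a locally finite $U$-invariant measure on $X_1$. A \emph{$U$-joining} of $(m_1,m)$ is a $\Delta(U)$-invariant measure on $X$ whose projections are positive multiples of $m_1$ and $m$.
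\end{definition}

\begin{definition}\label{def:alg}
Let $g_0\in G$ be such that $\Gamma'=g_0^{-1}\Gamma_1g_0\cap\Gamma_2$ has finite index in $\Gamma_2$, and let $z\in Z$. The image of a BR measure of $\Gamma'\bs G$ under
\[\Gamma'g\mapsto(\Gamma_1g_0gz,\Gamma_2g)\]
is called \emph{algebraic}. It is a \emph{finite cover self-joining} if $\Gamma'$ also has finite index in $g_0^{-1}\Gamma_1g_0$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $\Gamma_2$ is not a lattice, and let $m_1$ be any locally finite $U$-invariant measure on $X_1$. Then every ergodic $U$-joining of $(m_1,m)$ is a finite cover self-joining.

Consequently, $m$ has a $U$-joining with some locally finite measure on $X_1$ exactly when $\Gamma_1$ is commensurable with a conjugate of $\Gamma_2$.
\end{theorem}

\begin{corollary}
The conclusion of Theorem \ref{thm:main} holds whenever $\Gamma_2$ is Zariski dense, geometrically finite and of infinite covolume.
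\end{corollary}

Thus the conditions of \cite{Wa} on cusps and critical exponents are unnecessary, and one of the two groups needs no hypothesis. Theorem \ref{thm:main} is deduced from a statement in which the projection to $X_1$ need not be locally finite. A dichotomy of this kind for Kleinian groups is used in \cite{MO2}.

\begin{theorem}\label{thm:dichotomy}
Let $\mu$ be an ergodic $\Delta(U)$-invariant measure on $X$ with $(\pi_2)_*\mu=m$. Then $\mu$ is algebraic, or it is invariant under $(z,e)$ for some $z\in Z\setminus\{e\}$.
\end{theorem}

Divergence cannot be omitted. In \S\ref{ss:example} we show that the horocycle flow of a $\Z^3$-cover of a compact surface can be isomorphic to that of an incommensurable surface. We do not know whether Theorem \ref{thm:main} holds for every Zariski dense group of divergence type.

The outline of the proof is Ratner's, as in \cite{MO,Pa,Wa}: the fibers are finite, and the resulting set-valued map is equivariant under more than $U$. Those papers control the return times of $U$-orbits by Patterson--Sullivan estimates or by symbolic dynamics. We use neither shadow estimates in cusps nor equidistribution of horospheres. There are three steps that replace them.

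First, an element of $\Stab_G(xa_t)$ copies the return times of $xU$ from one place to another at scale $e^t$. This mechanism comes from the work of Landesberg and Lindenstrauss \cite{LL} on invariant Radon measures; see also \cite{LLLO}. We use it to show that return times avoid varieties at most scales. A mean porosity argument then gives a power bound, which is related to the quasi-decay of Patterson--Sullivan measures in \cite{DFSU}.

Second, two $U$-orbits that stay close up to time $T$ cannot come close again for a comparable time before $T^{3/2}$, unless the injectivity radius is extremely small. Polynomial gaps of this kind go back to Ratner \cite{Ra86}. Together with the power bound, they give an estimate that is summable over all scales of separation, including the scales at which return times do concentrate.

Third, that estimate forces non-atomic fiber measures to have positive dimension. Points of a fiber therefore separate at a positive proportion of scales, and some of those scales are suitable for Ratner's drift argument.

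Section \ref{s:prelim} fixes notation and collects the ergodic theorems we need. Section \ref{s:nonconc} proves the non-concentration estimate. Theorem \ref{thm:factor} is proved in \S\ref{s:rigid}, and Theorems \ref{thm:main} and \ref{thm:dichotomy} are proved in \S\ref{s:join}.

\section{Preliminaries and notation}\label{s:prelim}

Normalize the maximal curvature of $\HH$ to be $-1$. Fix $o\in\HH$ with stabilizer $K$, and let $t\mapsto a_to$ be a unit speed geodesic. Then
\[\fg=\bigoplus_{|j|\le\kappa}\fg_j,\qquad \Ad(a_t)|_{\fg_j}=e^{jt},\]
where $\kappa=1$ for real hyperbolic space and $\kappa=2$ otherwise. The groups $U$, $U^-$ and $Z$ have Lie algebras $\fu=\bigoplus_{j>0}\fg_j$, $\bigoplus_{j<0}\fg_j$ and $\fg_\kappa$. The space of $\Ad(U)$-fixed vectors is $\fg_\kappa$. We give $\fg$ the maximum norm in a basis adapted to the grading, and write $\zeta_j$ and $\zeta_\fu$ for the components of $\zeta$.

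The centralizer $M$ of $A$ in $K$ is connected. Put $P=MAU$ and $P^-=MAU^-$. We identify $\partial\HH$ with $G/P$ and write $g^+=gP$ for the endpoint of the ray $ga_to$. Set
\[\theta_t(g)=a_tga_{-t}.\]
For $t\ge0$, the map $\theta_t$ fixes $MA$ and contracts $U^-$. So it keeps bounded elements of $P^-$ bounded and small elements small, uniformly in $t\geq 0$. The same holds for $\theta_{-t}$ on $P$. The spaces $X_i$ carry the quotients of a left-invariant Riemannian metric on $G$.

By Le Donne and Rigot \cite{LR}, a stratified group of step at most two has a left-invariant homogeneous metric with the Besicovitch covering property, and the Lebesgue differentiation theorem holds for every Radon measure in that metric. Fix such metrics on $U$ and $U^-$. On $U$, write $|u|$ for the distance to $e$ and $B(r)=\{|u|<r\}$, so that $\theta_tB(r)=B(e^tr)$. Normalize Haar measure so that $B(r)$ has measure $r^D$, where $D=\sum_{j>0}j\dim\fg_j$. In particular, spheres are null.

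\subsection{PS and BR measures}\label{ss:BR}

Let $\Gamma$ be a non-elementary discrete group with critical exponent $\delta$. It is of \emph{divergence type} if $\sum_{\gamma\in\Gamma} e^{-\delta d(o,\gamma o)}=\infty$. A finite nonzero measure $\nu$ on $\partial\HH$ is \emph{$s$-conformal} if $d\gamma_*\nu/d\nu(\xi)=e^{s\beta_\xi(o,\gamma o)}$ for all $\gamma\in\Gamma$. Here $\beta_\xi(o,o')=\lim_{w\to\xi}(d(o,w)-d(o',w))$.

We use the Hopf--Tsuji--Sullivan theorem \cite[Ch.~1]{Ro}. If $\nu$ is $s$-conformal, then $s\ge\delta$, and one of two cases occurs:
\begin{itemize}
\item the Poincar\'e series converges at $s$, and the radial limit set is $\nu$-null;
\item the series diverges at $s=\delta$, the radial limit set is $\nu$-conull, and $\Gamma$ is ergodic for $\nu\times\nu$.
\end{itemize}
For a group of divergence type, the $\delta$-conformal measure is unique up to scale and has no atoms, and its support is the limit set. This is the \emph{Patterson--Sullivan} (PS) \emph{measure}.

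Let $\tilde\nu$ be the $M$-invariant lift of $\nu$ to $K$. The formula
\begin{equation}\label{eq:BR}
d\tilde m(ka_tu)=e^{st}\,d\tilde\nu(k)\,dt\,du
\end{equation}
identifies $s$-conformal measures with the nonzero Radon measures on $G$ that are left $\Gamma$-invariant, right $MU$-invariant, and satisfy $\tilde m(Ea_t)=e^{(s-D)t}\tilde m(E)$. When $\nu$ is the PS measure, the induced measure on $\Gamma\bs G$ is the \emph{BR measure}. From now on $\delta$, $\nu$, $\tilde m$ and $m$ refer to $\Gamma_2$. The next lemma is known.

\begin{lemma}\label{lem:basic}
Proper Zariski closed subsets of $G/P$ are $\nu$-null, and $m$ is $U$-ergodic.
\end{lemma}
\begin{proof}
Let $V$ be an irreducible closed set of least dimension with $\nu(V)>0$. Distinct $\Gamma_2$-translates of $V$ meet in null sets, while $\bigcup_\gamma\gamma V\times\gamma V$ is conull by ergodicity. Hence $V$ is $\Gamma_2$-invariant, and $V=G/P$ by Zariski density.

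By \cite[Prop.~1.3]{LLLO}, an ergodic $U$-invariant Radon measure on $X_2$ that is carried by the points $\Gamma_2g$ with $g^+$ radial is $P$-quasi-invariant. This applies to almost every ergodic component of $m$. By ergodicity, $P$ scales such a component by a character, so the component has the form \eqref{eq:BR}. Its conformal measure charges the radial limit set and is therefore a multiple of $\nu$.
\end{proof}

\begin{proposition}\label{prop:examples}
A Zariski dense group $\Gamma$ of divergence type is statistically Zariski dense in each of the following cases:
\begin{enumerate}
\item $\Gamma$ is normal in a discrete group $\Gamma_0$ with finite BMS measure;
\item $\Gamma\bs\HH^2$ is glued from pants whose cuff lengths lie in a compact subset of $(0,\infty)$.
\end{enumerate}
\end{proposition}
A group with finite BMS measure is of divergence type and has ergodic geodesic flow \cite{Ro}. So (1) includes the case $\Gamma=\Gamma_0$.
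\begin{proof}
(1) A non-elementary normal subgroup of divergence type has the same critical exponent as the ambient group \cite{MYJ}. By uniqueness, $\Gamma$ and $\Gamma_0$ have the same PS measure. Apply Birkhoff's theorem to the BMS measure of $\Gamma_0$, and recall that rays with a common endpoint are asymptotic. We obtain a compact set $C\subset G$ such that, for BR-a.e.\ $g$, we have $ga_t\in\Gamma_0C$ for a set of $t\in\N$ of lower density at least $1-\eps$. At these times, normality gives $\Stab_G(\Gamma ga_t)=c^{-1}\Gamma c$ with $c\in C$. Some finite tuple $\mathbf s$ in $\Gamma$ generates a Zariski dense subgroup \cite{Ti}. Take $\cC=\{c^{-1}\mathbf sc:c\in C\}$.

(2) The pants have bounded diameter. Their standard generating pairs, seen from any frame in the pants, range over a compact set of pairs that generate non-elementary Fuchsian groups.
\end{proof}

\subsection{Ergodic theorems}\label{ss:erg}

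We record return times with a weight. Put $\psi(\Gamma_2g)=e^{-N_0d(go,\Gamma_2o)}$. By \eqref{eq:BR}, the $\tilde m$-measure of balls grows at most exponentially, so $\psi\in L^1(m)$ for large $N_0$. Fix such an $N_0$ and scale $m$ so that $\int\psi\,dm=1$. Note that
\begin{equation}\label{eq:psi}
|\log\psi(xg)-\log\psi(x)|\le N_0\,d(o,go).
\end{equation}
For $x\in X_2$ define a measure on $U$ by
\[d\sigma_x(u)=\psi(xu)\,du.\]
Then $\sigma_{xu}(E)=\sigma_x(uE)$ and $0<\sigma_x(B(r))\le r^D$.

An \emph{extension} is a standard Borel $U$-space $Y$ with an invariant measure $\lambda$ and an equivariant map $\pi:Y\to X_2$ such that $\pi_*\lambda=m$. We regard $\psi$ as a function on $Y$ and write $\lambda_\psi$ for the probability measure $\psi\lambda$. For a function $f$ on $Y$, let
\[\cM f(\omega)=\sup_{r>0}\frac1{\sigma_{\pi\omega}(B(r))}\int_{B(r)}|f(\omega u)|\,d\sigma_{\pi\omega}(u).\]

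\begin{lemma}\label{lem:erg}
Let $(Y,\lambda)$ be an extension.
\begin{enumerate}
\item For $\alpha>0$ we have $\lambda_\psi\{\cM f>\alpha\}\le C\alpha^{-1}\|f\|_{L^1(\lambda_\psi)}$, where $C$ depends only on $U$.
\item If $\lambda$ is ergodic and $f\in L^1(\lambda)$, then for a.e.\ $\omega$,
\begin{equation}\label{eq:ratio}
\lim_{T\to\infty}\frac{\int_Uf(\omega u)e^{-|u|/T}\,du}{\int_U\psi(\omega u)e^{-|u|/T}\,du}=\int f\,d\lambda.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is the usual transference argument; compare \cite[\S3]{LLLO}. Restrict the supremum to $r\le r_0$. The Besicovitch property gives
\[\sigma_{\pi\omega}\{u\in B(R):\cM f(\omega u)>\alpha\}\le\frac C\alpha\int_{B(R+r_0)}|f(\omega u)|\,d\sigma_{\pi\omega}(u).\]
Integrate against $\lambda$ and divide by $R^D$. Then let $R\to\infty$, and afterwards $r_0\to\infty$.

(2) The kernel is a positive superposition of indicators of balls, so the ratio is bounded by $\cM(f/\psi)$. By (1), it suffices to prove \eqref{eq:ratio} for a family with dense span. It holds for $f=\psi$. If $f(\omega)=\phi(\omega)-\phi(\omega u_0)$ with $|\phi|\le\psi$, a change of variables bounds the ratio by $e^{|u_0|/T}-1$, so it holds for such $f$ as well. A bounded function that annihilates all these functions is invariant, hence constant, hence zero.
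\end{proof}

Let $\mu$ be an ergodic measure on $X$ with $(\pi_2)_*\mu=m$. Call $\omega\in X$ \emph{generic} for $\mu$ if \eqref{eq:ratio} holds for all $f\in C_c(X)$. Almost every point is generic. Since $z\in Z$ commutes with $U$,
\begin{equation}\label{eq:generic}
(y,x)\text{ generic for }\mu,\quad (yz,x)\text{ generic for }\mu'\quad\Longrightarrow\quad\mu'=\mu\cdot(z,e).
\end{equation}

\section{Non-concentration of return times near varieties}\label{s:nonconc}

This section shows that a set of return times lying very near a variety has small measure. The result used later is Proposition \ref{prop:decay}.

Let $\cP$ be the space of real polynomials on $U$ of weighted degree at most $d$, where coordinates on $\fg_j$ have weight $j$. Choose $d$ so that $\cP$ contains the homomorphisms $U\to\R$ and the matrix coefficients of $u\mapsto\Ad(u^{-1})$ on all exterior powers of $\fg$. The space $\cP$ is finite dimensional and invariant under left translations and under $\theta_t$. Write $\|p\|_S=\sup_S|p|$.

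\begin{definition}
A set $E\subset U$ is \emph{$t$-flat} if for each $u\in E$ there is a nonzero $p\in\cP$ such that
\[|p|\le e^{-t/30}\|p\|_{uB(e^t)}\quad\text{on }E\cap uB(e^t).\]
A subset $E$ of a $U$-space is \emph{$t$-flat} if $\{u:\omega u\in E\}$ is $t$-flat for every $\omega$.
\end{definition}

Subsets of $t$-flat sets are $t$-flat.

\begin{proposition}\label{prop:decay}
There are $c_0>0$ and increasing measurable sets $\cR_n\subset X_2$ with conull union such that the following hold for each $n$ and all $t\ge t_0(n)$.
\begin{enumerate}
\item If $x\in X_2$ and $E\subset U$ is a bounded measurable $t$-flat set with $xE\subset\cR_n$, then
\[\sigma_x(E)\le e^{-c_0t}\sigma_x(EB(e^t)).\]
\item If $(Y,\lambda)$ is an extension and $E\subset\pi^{-1}\cR_n$ is measurable and $t$-flat, then $\lambda_\psi(E)\le e^{-c_0t}$.
\end{enumerate}
\end{proposition}

We first treat one scale at a time. Call $t\in\N$ \emph{$\eta$-good for $x$} if
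\[\sigma_x\{u\in B(e^t):|p(u)|\ge\eta\|p\|_{B(e^t)}\}\ge\eta\,\sigma_x(B(5e^t))\quad\text{for all }p\in\cP.\]

\begin{lemma}\label{lem:good}
For every $\eps>0$ there is $\eta\in(0,1)$ such that, for $m$-a.e.\ $x$, the $\eta$-good integers have lower density at least $1-\eps$.
\end{lemma}
\begin{proof}
Take $\cC$ from Definition \ref{def:szd} with $\eps/2$ in place of $\eps$. For $h\in G$ and $u\in U$ with $hu\in UP^-$, write
\begin{equation}\label{eq:bruhat}
hu=\Phi_h(u)\,b_h(u),\qquad\Phi_h(u)\in U,\quad b_h(u)\in P^-.
\end{equation}
Then $\Phi_h$ is a diffeomorphism between open subsets of $U$.

Let $\mathbf s\in\cC$ and let $p\in\cP$ satisfy $\|p\|_{B(1)}=1$. The conditions $h\in UP^-$ and $p(\Phi_h(e))\neq0$ define a nonempty Zariski open set. Some word in $\mathbf s$ therefore satisfies them, and the same word works for all pairs near $(\mathbf s,p)$. By compactness there are $k\in\N$, $c>0$ and a compact set $C\subset P^-$ with the following property. For every such $(\mathbf s,p)$ there is $h\in\langle\mathbf s\rangle$ for which $\Phi_h$ is defined on $B(e^{-k})$ and satisfies there
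\[\Phi_h\in B(e^k),\qquad|p\circ\Phi_h|\ge c\|p\|_{B(e^k)},\qquad\operatorname{Jac}\Phi_h\ge c,\qquad b_h\in C.\]

Suppose that $t\ge 0$ and $\Stab_G(xa_t)$ contains the entries of $\mathbf s$. Then for $u\in B(e^{-k})$,
\[x\theta_t(u)=xa_thua_{-t}=x\,\theta_t(\Phi_h(u))\,\theta_t(b_h(u)).\]
The last factor is bounded independently of $t$. By \eqref{eq:psi}, the values of $\psi$ at $x\theta_t(u)$ and $x\theta_t(\Phi_h(u))$ are comparable. Changing variables, we find $c'>0$ such that for all these $t$ and all $p\in\cP$,
\begin{equation}\label{eq:copy}
\sigma_x\{u\in B(e^{t+k}):|p(u)|\ge c\|p\|_{B(e^{t+k})}\}\ge c'\sigma_x(B(e^{t-k})).
\end{equation}

The function $f(t)=\log\sigma_x(B(e^t))$ is increasing and at most $Dt$. Hence
\[\sum_{t<N}\big(f(t+k+2)-f(t-k)\big)\le(2k+2)DN+O_x(1).\]
The summand thus exceeds $(4k+4)D/\eps$ only on a set of upper density at most $\eps/2$. Outside that set, \eqref{eq:copy} and $e^2>5$ show that $t+k$ is $\eta$-good, with $\eta$ independent of $x$.
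\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Put $\alpha=1/(60d)$ and take $\eta$ from Lemma \ref{lem:good} with $\eps=\alpha/4$. Let $\cR_n$ be the set of $x$ such that, for every $t\ge n$, the interval $I_t=[(1-\alpha)t,t-1]$ contains at least $\alpha t/2$ integers that are $\eta$-good for $x$. These sets increase to a conull set.

Equivalence of norms on $\cP$ and scaling give two facts. First,
\[\|p\|_{uB(r)}\gg(r/R)^d\|p\|_{uB(R)}\quad\text{for }r\le R.\]
Second, there is $\rho\in(0,1)$ such that $|p(v)-p(v')|\le\frac\eta2\|p\|_{uB(r)}$ whenever $v\in uB(r)$ and $v'\in vB(\rho r)$.

Let $E$ be as in (1). Take $u\in E$ and $r=e^j$, where $j\in I_t$ is $\eta$-good for $xu$. Let $p$ be given by flatness at $u$. By the first fact, $|p|\ll e^{-t/60}\|p\|_{uB(r)}$ on $E\cap uB(2r)$. So for large $t$ the set
\[H(u,r)=\{v\in uB(r):|p(v)|\ge\eta\|p\|_{uB(r)}\}\]
satisfies
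\begin{equation}\label{eq:hole}
\operatorname{dist}(H(u,r),E)\ge\rho r,\qquad\sigma_x(H(u,r))\ge\eta\,\sigma_x(uB(5r)).
\end{equation}
For each $u\in E$ choose such radii $r_1(u)<\dots<r_N(u)$ with $r_{k+1}(u)\ge2r_k(u)/\rho$. We may use the same $N\gg t$ for all $u$, with an implied constant depending only on $\alpha$ and $\rho$. Define open sets $O_k=\bigcup_{u\in E}uB(r_k(u))$.

\smallskip
\noindent\textbf{Claim.} $\sigma_x(O_{k+1})\ge(1+\eta)\sigma_x(O_k)$.
\smallskip

Write $R(u)=r_{k+1}(u)$. Call $u\in E$ \emph{dominant} if there is no $u'\in E$ with $R(u')\ge2R(u)$ and $d(u,u')\le R(u')$. Starting at any $u\in E$ and passing to such a $u'$ for as long as possible, we reach a dominant point $u_*$ with $R(u_*)\ge R(u)$ and $d(u,u_*)\le2R(u_*)$. So the balls $u_*B(3R(u_*))$ with $u_*$ dominant cover $O_k$.

The function $R$ takes finitely many values. Choose greedily, in order of decreasing radius, a maximal disjoint family of balls $u_iB(R(u_i))$ with dominant centers. The balls $u_iB(5R(u_i))$ then cover $O_k$. The sets $H_i=H(u_i,R(u_i))$ are disjoint subsets of $O_{k+1}$, and their total measure is at least $\eta\sigma_x(O_k)$ by \eqref{eq:hole}.

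It remains to check that $H_i$ misses $O_k$. If $H_i$ meets $u'B(r_k(u'))$, then $r_k(u')\ge\rho R(u_i)$ by \eqref{eq:hole}. Hence $R(u')\ge2R(u_i)$ and
\[d(u_i,u')\le R(u_i)+r_k(u')\le R(u').\]
This contradicts the dominance of $u_i$ and proves the claim.

Since $E\subset O_1$ and $O_N\subset EB(e^t)$, part (1) follows. For (2), apply (1) to $\{u\in B(R):\omega u\in E\}$ and integrate against $\lambda$. This gives $R^D\lambda_\psi(E)\le e^{-c_0t}(R+e^t)^D$. Let $R\to\infty$.
\end{proof}

\section{Rigidity of equivariant set-valued maps}\label{s:rigid}

Let $\Up$ be as in Theorem \ref{thm:factor}. Its \emph{graph measure} is the $\Delta(U)$-invariant measure on $X$ that projects to $m$ and has fiber measures uniform on the sets $\Up(x)$. The goal of this section is the following.

\begin{theorem}\label{thm:rigid}
If the graph measure of $\Up$ is ergodic, then there are a finite $\Gamma_2$-orbit $F\subset X_1$ and $z\in Z$ such that $\Up(\Gamma_2g)=Fgz$ almost everywhere. In particular, the graph measure is algebraic.
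\end{theorem}

This implies Theorem \ref{thm:factor}. Indeed, $m$ is ergodic, so an invariant subset of the graph has fibers of a.e.\ constant cardinality. The graph therefore splits into at most $\ell$ ergodic pieces, and each piece is the graph of an equivariant set-valued map.

The results of \S\S\ref{ss:thin}--\ref{ss:sep} on general invariant measures will be used again in \S\ref{s:join}.

\subsection{Notation}

For $y\in X_1$ and $n\in\N$, put
\begin{gather*}
\inj(y)=\inf\{|\zeta|:0\ne\zeta\in\fg,\ y\exp\zeta=y\},\\
\cT_n=\{y\in X_1:\inj(ya_s)\ge e^{-s/4}\text{ for all }s\ge n\}.
\end{gather*}
Call $y$ \emph{cuspidal} if $\Stab_G(y)\cap U\neq\{e\}$. This property is $U$-invariant. An ergodic measure on $X$ is \emph{cuspidal} if $y$ is cuspidal for a.e.\ $(y,x)$.

For $t\ge0$ define
\[\|\zeta\|_t=e^{\kappa t}|\Ad(a_{-t})\zeta|=\max_je^{(\kappa-j)t}|\zeta_j|,\qquad\cD_t=\{\zeta\in\fg:\|\zeta\|_t\le1\}.\]
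The sets $\cD_t$ decrease to the unit ball of $\fg_\kappa$. We will use that
\begin{equation}\label{eq:up}
|\Ad(a_{-s})\zeta|\le e^{\kappa(s-t)}|\Ad(a_{-t})\zeta|\qquad(s\ge t).
\end{equation}
The norm $\|\cdot\|_t$ measures divergence along $B(e^t)$. With constants depending only on $G$,
\begin{equation}\label{eq:shear}
\|\Ad(u)\zeta\|_t\asymp\|\zeta\|_t\ \text{ for }u\in B(e^t),\qquad\sup_{u\in B(e^t)}|(\Ad(u^{-1})\zeta)_\kappa|\asymp\|\zeta\|_t.
\end{equation}
Conjugation by $a_t$ reduces both statements to $t=0$, where the first is clear. The supremum is then a seminorm whose kernel is $U$-invariant and contains no nonzero $U$-fixed vector. So it is a norm.

\subsection{Cusps and the thin part of $X_1$}\label{ss:thin}

Here $\mu$ is any ergodic $\Delta(U)$-invariant measure on $X$ with $(\pi_2)_*\mu=m$.

\begin{lemma}\label{lem:cusp}
If $\mu$ is cuspidal, then it is carried by $y_0U\times X_2$ for a compact orbit $y_0U$, and it is invariant under $(z,e)$ for some $z\in Z\setminus\{e\}$.
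\end{lemma}
\begin{proof}
If $\Gamma_1g$ is cuspidal, then $g^+$ is one of the countably many fixed points of nontrivial unipotent elements of $\Gamma_1$. By ergodicity, after conjugating $\Gamma_1$ we may assume that $\mu$ is carried by $(\Gamma_P\bs P)\times X_2$, where $\Gamma_P=\Gamma_1\cap P$ meets $U$ nontrivially. An element of $P\setminus MU$, or its inverse, contracts $U$ by conjugation. Discreteness therefore gives $\Gamma_P\subset MU$.

Let $P$ act affinely on $U=P/MA$. We use the following form of Auslander's theorem on discrete subgroups of $U\rtimes M$ \cite{AX}. After conjugation by an element of $U$, the group $\Gamma_P$ preserves a connected subgroup $V\subset U$ and acts cocompactly on it, and a finite index subgroup acts on $V$ by left translations.

Suppose that $V\ne U$, and choose a nonzero homomorphism $l:U\to\R$ vanishing on $V$. Let $C\subset P$ be compact. Every element of $\Gamma_P$ lies in $VM$, so $l$ is bounded on $\Gamma_PC\cdot e$. For $b\in C$, the polynomial $p(u)=l(bu\cdot e)$ is thus uniformly bounded on $\{u:bu\in\Gamma_PC\}$, while $\|p\|_{B(e^t)}\gg e^t$. Hence $(\Gamma_P\bs\Gamma_PC)\times\cR_n$ is $t$-flat for all large $t$, and it is null by Proposition \ref{prop:decay}. This is impossible, as $C$ and $n$ are arbitrary.

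So $V=U$. Then $\Gamma_P\cap U$ is a lattice in $U$ and has finite index in $\Gamma_P$. The $U$-orbits in $\Gamma_P\bs P$ are compact and are parametrized by the manifold $\Gamma_PU\bs P$. Ergodicity selects one orbit $y_0U$. The lattice $\Stab_U(y_0)$ contains a nontrivial central element, which fixes $y_0U$ pointwise.
\end{proof}

\begin{lemma}\label{lem:noeigen}
An ergodic graph measure is not cuspidal.
\end{lemma}
\begin{proof}
Otherwise $\Up(x)\subset y_0U$ a.e., with $y_0U$ compact. Choose a nonzero homomorphism $l:U\to\R$ that maps $\Stab_U(y_0)$ into $2\pi\Z$. The function $f(x)=\prod_{y_0u\in\Up(x)}e^{il(u)}$ satisfies $f(xu)=e^{i\ell\, l(u)}f(x)$. So $f_\tau(x)=f(xa_\tau)\overline{f(x)}$ satisfies
\[f_\tau(xu)=e^{ip_\tau(u)}f_\tau(x),\qquad p_\tau=(e^{-\tau}-1)\ell\, l.\]
For each large $t\in\N$ choose $\tau>0$ with $\|p_\tau\|_{B(e^t)}=1$. As $t\to\infty$ we have $\tau\to0$, so $f_\tau\to1$ in $L^1(m_\psi)$.

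Consider the $\sigma_x$-average of $|f_\tau(xu)-f_\tau(x)|$ over $B(e^t)$. It is at most $|f_\tau(x)-1|+\cM(f_\tau-1)(x)$, which tends to $0$ in measure. However, it is at least $\eta^2/2$ when $t$ is $\eta$-good for $x$. By Lemma \ref{lem:good} with $\eps=1/2$, for infinitely many $t$ this happens on a set of $m_\psi$-measure at least $1/4$. This is a contradiction.
\end{proof}

We next prove a non-divergence statement in the spirit of \cite{KLW}. It needs an algebraic fact.

\begin{lemma}\label{lem:nilp}
There is $c>0$ with the following property. Let $\fn\subset\fg$ be a nilpotent subalgebra of dimension $k\ge1$, and define $L_u:\fn\to\fu$ by $L_u\zeta=(\Ad(u^{-1})\zeta)_\fu$. Then $\sup_{u\in B(1)}\|\wedge^kL_u\|\ge c$.
\end{lemma}
\begin{proof}
The nilpotent subalgebras form a compact subset of the Grassmannian, and $\wedge^kL_u$ is polynomial in $u$. So it suffices to find, for each $\fn$, one $u\in U$ with $L_u$ injective. The kernel of $L_u$ consists of the elements of $\fn$ that vanish at the point $uP^-$ of $G/P^-\cong\partial\HH$.

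The Zariski closure of $\exp\fn$ is connected and nilpotent, so it is the direct product of a torus $T$ and a unipotent group $V$. Point stabilizers are algebraic, and they split accordingly. Since $V$ lies in a conjugate of $U$, it acts freely off one point of $\partial\HH$. The torus has countably many algebraic subgroups. For each one of positive dimension, its Lie algebra vanishes only on a closed nowhere dense subset of $\partial\HH$. Baire's theorem provides the required $u$.
\end{proof}

\begin{proposition}\label{prop:thin}
If $\mu$ is not cuspidal, then $\mu_\psi(\cT_n\times\cR_n)\to1$ as $n\to\infty$.
\end{proposition}
\begin{proof}
Let $E_t$ be the set of $y\in X_1$ for which some $\zeta\ne0$ satisfies
\begin{equation}\label{eq:Et}
ya_t\exp\zeta=ya_t,\qquad|\zeta|\le e^{-t/40},\qquad|\zeta_\fu|\le e^{-t/20}|\zeta|.
\end{equation}
We claim that $E_t$ is $t$-flat for large $t$. Let $y\in E_t$. By the Zassenhaus--Kazhdan--Margulis theorem \cite[Thm.~8.16 and its proof]{Rag}, the vectors in a fixed neighborhood of $0$ whose exponentials lie in the discrete group $\Stab_G(ya_t)$ generate a nilpotent subalgebra $\fn$. It is nonzero because $y\in E_t$.

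Suppose that $u\in B(1)$ and $y\theta_t(u)\in E_t$, with vector $\zeta$. Since $y\theta_t(u)a_t=ya_tu$, we have $\Ad(u)\zeta\in\fn$. The last condition in \eqref{eq:Et} then gives $\|\wedge^kL_u\|\ll e^{-t/20}$, where $k=\dim\fn$. By Lemma \ref{lem:nilp}, a coordinate of $\wedge^kL_u$ with largest supremum on $B(1)$ proves the claim.

Let $t_i=(19/18)^i$. By Proposition \ref{prop:decay}(2) for the sets $E_{t_i}\times\cR_n$ and the Borel--Cantelli lemma, for a.e.\ $(y,x)$ the point $y$ lies in only finitely many $E_{t_i}$. So it suffices to show that a non-cuspidal point $y\notin\bigcup_n\cT_n$ lies in infinitely many of them.

For arbitrarily large $s$ there is $\zeta\neq0$ with $y\exp\zeta=y$ such that $f(r)=|\Ad(a_{-r})\zeta|$ satisfies $f(s)\le e^{-s/4}$. Write $f=\max(f^+,f^-)$, where $f^+$ is the norm of the $\fu$-component and $f^-$ is the norm of the rest. Then $e^rf^+(r)$ is nonincreasing and $f^-$ is nondecreasing. Also $f^->0$, since $y$ is not cuspidal.

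Let $r\ge0$ be least with $f^+(r)\le f^-(r)$. If $r\le s$, then $f(r)=f^-(r)\le e^{-s/4}$. If $r>s$, then $f(r)=f^+(r)\le e^{s-r}e^{-s/4}$. In both cases
\[\inj(ya_r)\le f(r)\le e^{-\max(r,s)/4}.\]
In particular $r\to\infty$ as $s\to\infty$. Choose $t=t_i$ with $0.9t\le r\le0.95t$. Then
\[f(t)\le e^{2(t-r)-r/4}\le e^{-t/40},\qquad f^+(t)\le e^{r-t}f^-(r)\le e^{-t/20}f(t).\]
Thus $y\in E_{t_i}$.
\end{proof}

\subsection{Separation of nearby orbits}\label{ss:sep}

\begin{lemma}\label{lem:gap}
For each $n$, all integers $j\ge j_0(n)$, and all $y,y'\in X_1$, the set
\[E_j(y,y')=\{u\in U:yu\in\cT_n,\ y'u\in yu\exp(\cD_j\setminus\cD_{j+1})\}\]
is $(3j/2)$-flat.
\end{lemma}
\begin{proof}
Put $s=3j/2$. After a translation, it suffices to check flatness at $e$, assuming that $e$ belongs to the set. So $y\in\cT_n$ and $y'=y\exp\zeta$ with $\zeta\in\cD_j\setminus\cD_{j+1}$.

Let $u\in B(e^s)$ satisfy $y'u=yu\exp\zeta'$ with $\zeta'\in\cD_j$. Then
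\[ya_s\exp(\Ad(a_{-s})\zeta)=y'a_s=ya_s\exp(\Ad(a_{-s}u)\zeta').\]
By \eqref{eq:up} and \eqref{eq:shear}, both exponents have norm $O(e^{\kappa(s-2j)})=O(e^{-s/3})$. Since $\inj(ya_s)\ge e^{-s/4}$, they are equal when $j$ is large. Therefore
\[|\Ad(u^{-1})\zeta|=|\zeta'|\le1.\]
On the other hand, $|\zeta_\kappa|\le1$ and $\zeta\notin\cD_{j+1}$, so $\|\zeta\|_s\ge e^{s-j-1}=e^{s/3-1}$. By \eqref{eq:shear}, some coordinate $p(u)$ of $\Ad(u^{-1})\zeta$ has $\|p\|_{B(e^s)}\gg e^{s/3}$. This polynomial proves flatness.
\end{proof}

\begin{corollary}\label{cor:iso}
Let $\lambda$ be a measure on $X_1\times X_1\times X_2$ that is invariant under the diagonal action of $U$ and projects to $m$. For each $n$ and all sufficiently large integers $j$, with a threshold depending only on $n$,
\[\lambda_\psi\{(y,y',x):y\in\cT_n,\ x\in\cR_n,\ y'\in y\exp(\cD_j\setminus\fg_\kappa)\}\le e^{-c_0j}.\]
\end{corollary}
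\begin{proof}
We have $\cD_j\setminus\fg_\kappa=\bigcup_{i\ge j}(\cD_i\setminus\cD_{i+1})$. By Lemma \ref{lem:gap} and Proposition \ref{prop:decay}(2), the left side is at most $\sum_{i\ge j}e^{-3c_0i/2}$.
\end{proof}

\subsection{From $U$-equivariance to $AM$-equivariance}

For the rest of the section, $\Up$ has ergodic graph measure $\mu$. By Lemma \ref{lem:noeigen}, Proposition \ref{prop:thin} applies to $\mu$.

\begin{proposition}\label{prop:AM}
After replacing $\Up$ by $\Up z_0$ for some $z_0\in Z$, for every $h\in MA$ we have $\Up(xh)=\Up(x)h$ almost everywhere.
\end{proposition}
\begin{proof}
The map $\Up^h(x)=\Up(xh^{-1})h$ is $U$-equivariant. Its graph measure $\mu^h$ is a multiple of a translate of $\mu$, so it is ergodic. By Lusin's theorem, $\Up^h\to\Up$ in $m_\psi$-measure as $h\to e$. Let $\lambda$ be the measure over $m$ whose fiber measures are uniform on $\Up(x)\times\Up^h(x)$.

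Fix $n$ with $\mu_\psi(\cT_n\times\cR_n)>1/2$. Then fix $j$ to which Corollary \ref{cor:iso} applies and with $e^{-c_0j}<1/(4\ell)$. For $h$ near $e$, the triples with $(y,x)\in\cT_n\times\cR_n$ and $y'\in y\exp\cD_j$ have $\lambda_\psi$-measure greater than $1/(4\ell)$. By the corollary, $y'\in yZ$ on a set of positive measure. Now \eqref{eq:generic} gives
\[\Up^h=\Up z(h)\quad\text{for some }z(h)\in Z.\]
The element $z(h)$ is unique. Indeed, if $\Up z=\Up$, then $z^{\ell!}$ fixes the points of $\Up(x)$, and these points are not cuspidal.

The set of $h$ for which $z(h)$ exists is a subgroup, and
\[z(hh')=z(h')\cdot h'^{-1}z(h)h'.\]
This subgroup is open, so it is the connected group $MA$. Replacing $\Up$ by $\Up z_0$ multiplies $z(h)$ by $h^{-1}z_0hz_0^{-1}$. As $\Ad(a_{-1})-1$ is invertible on $\fg_\kappa$, we can arrange that $z(a_1)=e$. The identity $z(ha_1)=z(a_1h)$ then reads $a_{-1}z(h)a_1=z(h)$, so $z(h)=e$.
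\end{proof}

The map $g\mapsto\Up(\Gamma_2g)g^{-1}$ is now essentially right $P$-invariant. After changing $\Up$ on a null set, we may therefore write
\begin{equation}\label{eq:F}
\Up(\Gamma_2g)=F(g^+)g,\qquad F(\gamma\xi)=F(\xi)\gamma^{-1}\quad(\gamma\in\Gamma_2).
\end{equation}
Here $F$ is a measurable map from a $\Gamma_2$-invariant $\nu$-conull subset of $\partial\HH$ to the $\ell$-element subsets of $X_1$. We work inside the corresponding $P$-invariant conull subset of $X_2$.

\subsection{From $AMU$-equivariance to $G$-equivariance}

It remains to show that $F$ is constant. As in \cite{Ra82a,FS,MO,Pa}, we compare long pieces of nearby horospheres. We then magnify at a density point that is a radial limit point.

Put $L=e^{21D}$. Call $t\ge0$ a \emph{doubling scale} for $x$ if
\[\sigma_x(B(4e^t))\le L\sigma_x(B(e^t)).\]
For each $x$ and all large $s$, there is a doubling scale in $[0.8s,0.9s]$. Otherwise, taking steps of length $2$ would give $e^{Ds}\ge L^{s/20-1}\sigma_x(B(1))$.

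By Proposition \ref{prop:thin} and Lusin's theorem, there are $n$ and a compact set $\Omega\subset\cR_n$, of $m_\psi$-measure as close to $1$ as we wish, on which $\Up$ is continuous and satisfies $\Up(x)\subset\cT_n$. By Lemma \ref{lem:erg}(1), we may choose $\Omega$ so that
\[X_2^*=\{x:\cM\mathbf 1_{X_2\setminus\Omega}(x)\le1/(10L)\}\]
has positive measure.

\begin{lemma}\label{lem:compare}
There is a neighborhood $\mathcal O$ of $e$ in $G$ with the following property. Let $x\in X_2^*$, let $t$ be a doubling scale for $x$, and suppose that $x'=x\theta_t(h)\in X_2^*$ with $h\in\mathcal O$. Then for every $y\in\Up(x)$ there is $\zeta\in\fg$ such that
\[y\exp(\zeta)\theta_t(h)\in\Up(x'),\qquad|\Ad(a_{-t})\zeta|\ll e^{-\kappa t/3}.\]
\end{lemma}
\begin{proof}
Fix an integer $j_1\ge\max(j_0(n),t_0(n))$ with $L\sum_{j\ge j_1}e^{-c_0j}<1/(2\ell)$. Conjugating \eqref{eq:bruhat} by $a_t$, write
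\[\theta_t(h)^{-1}u=u'b(u)\quad\text{for }u\in B(4e^t),\]
with $u'\in U$ and $b(u)\in P^-$. Thus $xu=x'u'b(u)$. If $\mathcal O$ is small, the following hold uniformly in $t\ge0$:
\begin{itemize}
\item $b(u)$ is as close to $e$ as we wish;
\item the map $u\mapsto u'$ sends $B(e^t)$ into $B(2e^t)$, and its image contains $B(2e^t)$;
\item this map carries $\sigma_x$ to $\sigma_{x'}$ up to a factor between $1/2$ and $2$.
\end{itemize}
The last point uses \eqref{eq:psi} and the fact that the Jacobian is close to $1$.

Let $J=\{u\in B(e^t):xu\in\Omega,\ x'u'\in\Omega\}$. Since $\sigma_{x'}(B(2e^t))\le2L\sigma_x(B(e^t))$,
\[\sigma_x(B(e^t)\setminus J)\le\frac{\sigma_x(B(e^t))+2\sigma_{x'}(B(2e^t))}{10L}\le\frac12\sigma_x(B(e^t)).\]
Shrink $\mathcal O$ using the uniform continuity of $\Up$ on $\Omega$. Then for $u\in J$, the set
\[\Up(x')\theta_t(h)^{-1}u=\Up(x'u')b(u)\]
meets $yu\exp\cD_{j_1}$. Hence there are $y'\in\Up(x')\theta_t(h)^{-1}$ and $J'\subset J$ such that
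\[\sigma_x(J')\ge\frac1{2\ell}\sigma_x(B(e^t)),\qquad y'u\in yu\exp\cD_{j_1}\ \text{ for }u\in J'.\]

For $j_1\le j\le2t/3$, Lemma \ref{lem:gap} and Proposition \ref{prop:decay}(1) give
\[\sigma_x(J'\cap E_j(y,y'))\le e^{-c_0j}\sigma_x(B(2e^t))\le Le^{-c_0j}\sigma_x(B(e^t)).\]
By the choice of $j_1$, some $u\in J'$ lies in none of these sets. For this $u$ we have $y'u=yu\exp\zeta'$ with $\zeta'\in\cD_{2t/3}$. Take $\zeta=\Ad(u)\zeta'$. Then $y'=y\exp\zeta$, and the bound follows from \eqref{eq:up} and \eqref{eq:shear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
For $g\in G$, define the PS measure on $U^-$ by
\[d\nu_g(w)=e^{\delta\beta_{(gw)^+}(o,gwo)}\,d\nu((gw)^+).\]
It satisfies $\nu_{\gamma g}=\nu_g$ for $\gamma\in\Gamma_2$, and $\nu_{va_s}(S)=e^{\delta s}\nu_e(v\theta_s(S))$ for $v\in U^-$. On the conull set $U^-P$, the measure $\tilde m$ is equivalent to the product of $\nu_e$ and Haar measure. So for some $b\in P$ the set
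\[S=\{v\in U^-:\Gamma_2vb\in X_2^*\}\]
has positive $\nu_e$-measure.

Choose a density point $v_0\in S$ such that $v_0^+$ is radial. There are $s_i\to\infty$ and $\gamma_i\in\Gamma_2$ for which $g_i=\gamma_iv_0a_{s_i}$ is bounded. Let $B^-$ be the closed unit ball of $U^-$, and put
\[S_i=\{w\in B^-:v_0\theta_{s_i}(w)\in S\},\qquad V_i=\{(g_iw)^+:w\in S_i\}.\]
Then $\nu_{g_i}(S_i)/\nu_{g_i}(B^-)\to1$. Since $g_i$ is bounded, $\nu_{g_i}$ is uniformly comparable with $\nu$ on $B^-$, and $(g_iB^-)^+$ contains a ball of fixed radius about the limit point $g_i^+$. Consequently
\begin{equation}\label{eq:Vi}
\liminf_{i\to\infty}\nu(V_i)>0.
\end{equation}

Fix $f_0\in F(v_0^+)$, and put $x=\Gamma_2v_0b$ and $y=f_0v_0b\in\Up(x)$. For large $i$ choose a doubling scale $t_i\in[0.8s_i,0.9s_i]$ for $x$. Let $w\in S_i$ and $v=v_0\theta_{s_i}(w)$. Then $vb=v_0b\,\theta_{t_i}(h)$, where
\[h=\theta_{-t_i}(b)^{-1}\,\theta_{s_i-t_i}(w)\,\theta_{-t_i}(b).\]
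As $i\to\infty$, $h$ tends to $e$ uniformly in $w$. Apply Lemma \ref{lem:compare} with $x'=\Gamma_2vb$. By \eqref{eq:F} and \eqref{eq:up}, we obtain $f\in F(v^+)$ and $\zeta\in\fg$ with
\[fv_0b=f_0v_0b\exp\zeta,\qquad|\Ad(a_{-s_i})\zeta|\ll e^{\kappa(s_i-4t_i/3)}\le e^{-s_i/15}.\]
Since $\gamma_iv_0b=g_i\theta_{-s_i}(b)a_{-s_i}$, the first identity becomes
\[f\gamma_i^{-1}=f_0\gamma_i^{-1}\exp\big(\Ad(g_i\theta_{-s_i}(b))\Ad(a_{-s_i})\zeta\big).\]
Here $g_i\theta_{-s_i}(b)$ is bounded, and $f\gamma_i^{-1}\in F(\gamma_iv^+)=F((g_iw)^+)$. We have shown that
\[\operatorname{dist}(F(\xi),f_0\gamma_i^{-1})\ll e^{-s_i/15}\quad\text{for all }\xi\in V_i.\]

If $(\xi,\xi')$ lies in $V_i\times V_i$ for infinitely many $i$, it follows that the finite sets $F(\xi)$ and $F(\xi')$ intersect. By \eqref{eq:Vi}, such pairs have positive measure. By Fubini's theorem, there is $y_0\in X_1$ with $\nu\{\xi:y_0\in F(\xi)\}>0$.

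The invariant set $\{(y_0g,\Gamma_2g):g\in G\}$ therefore has positive $\mu$-measure, and so it is conull. This means that $F(\xi)\subset y_0\Gamma_2$ for a.e.\ $\xi$. In particular $F$ takes countably many values, so the $\Gamma_2$-invariant set $\{(\xi,\xi'):F(\xi)=F(\xi')\}$ has positive measure. By ergodicity of $\nu\times\nu$, the map $F$ is a.e.\ constant. Its value is $\Gamma_2$-invariant by \eqref{eq:F}, so it equals $y_0\Gamma_2$.

Finally, write $y_0=\Gamma_1g_0$. Its stabilizer $g_0^{-1}\Gamma_1g_0\cap\Gamma_2$ has index $\ell$ in $\Gamma_2$. Undoing the translation by $z_0$ gives the measure of Definition \ref{def:alg}.
\end{proof}

\section{Joinings}\label{s:join}

Let $\mu$ be an ergodic $\Delta(U)$-invariant measure on $X$ with $(\pi_2)_*\mu=m$. Denote its fiber probability measures on $X_1$ by $\mu_x$. The remaining ingredient is the following result, proved in \S\ref{ss:fibers}.

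\begin{theorem}\label{thm:fibers}
Suppose that $\mu$ is not invariant under $(z,e)$ for any $z\in Z\setminus\{e\}$. Then there is $\ell\in\N$ such that almost every $\mu_x$ is the uniform measure on $\ell$ points.
\end{theorem}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:dichotomy}}

Under the hypothesis of Theorem \ref{thm:fibers}, $\mu$ is the graph measure of $\Up(x)=\operatorname{supp}\mu_x$. So Theorem \ref{thm:dichotomy} follows from Theorem \ref{thm:rigid}.

For Theorem \ref{thm:main} we use two results of Ratner \cite{Ra91}, both valid for any discrete group $\Gamma<G$. A probability measure on $\Gamma\bs G$ that is invariant and ergodic under a unipotent one-parameter subgroup $W$ is the homogeneous measure on $\Gamma\bs\Gamma Hg$. Here $H\supset gWg^{-1}$ is closed and connected, and $\Gamma\cap H$ is a lattice in $H$. Moreover, only countably many groups $H$ arise in this way.

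\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu$ be an ergodic joining, scaled so that it projects to $m$. Suppose that it is invariant under $(z,e)$, where $z=\exp\zeta$ and $0\ne\zeta\in\fg_\kappa$. Then it is also invariant under $(e,z)$. Choose a compact set $C\subset X_1$ with $0<\mu(C\times X_2)<\infty$. Project $\mu|_{C\times X_2}$ to $X_2$ and average over $\exp([0,1]\zeta)$. This gives a nonzero finite $\exp(\R\zeta)$-invariant measure that is bounded above by $m$.

Since $\Gamma_2$ is not a lattice, Ratner's results give a proper subalgebra $\mathfrak h\subset\fg$ with $\tilde m\{g:\Ad(g)\zeta\in\mathfrak h\}>0$. By Fubini's theorem and analyticity on the connected group $P$, the Zariski closed set
\[\{gP:\Ad(gP)\zeta\subset\mathfrak h\}\]
has positive $\nu$-measure. It is a proper subset of $G/P$ because $\fg$ is simple. This contradicts Lemma \ref{lem:basic}.

By Theorem \ref{thm:dichotomy}, $\mu$ is algebraic. After a conjugation and a translation, we may take $g_0=z=e$ in Definition \ref{def:alg}. The lift of $(\pi_1)_*\mu$ to $G$ is then proportional to
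\[\tilde m'=\sum_{\gamma\in\Gamma_1/\Gamma'}\gamma_*\tilde m,\qquad\Gamma'=\Gamma_1\cap\Gamma_2.\]
By hypothesis $\tilde m'$ is Radon. It is left $\Gamma'$-invariant and transforms under $P$ as $\tilde m$ does, so it comes from a $\delta$-conformal measure for $\Gamma'$. The group $\Gamma'$ has finite index in $\Gamma_2$, so it is of divergence type with exponent $\delta$. Uniqueness gives $\tilde m'=c\tilde m$ with $c<\infty$. Hence $\tilde m$ is $\Gamma_1$-invariant and $[\Gamma_1:\Gamma']=c$. So $\mu$ is a finite cover self-joining.

For the last assertion, decompose an arbitrary joining into ergodic components. Almost every component has a locally finite projection to $X_1$. Since $m$ is ergodic, almost every component also projects to a multiple of $m$. Thus the existence of a joining implies commensurability up to conjugacy. Definition \ref{def:alg} gives the converse.
\end{proof}

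\subsection{Finiteness of the fibers}\label{ss:fibers}

\begin{proof}[Proof of Theorem \ref{thm:fibers}]
The function $(y,x)\mapsto\mu_x(\{y\})$ is invariant, hence a.e.\ constant. If the constant is positive, we are done. Suppose that it is zero. By \eqref{eq:generic} and the hypothesis, each set $yZ\times\{x\}$ contains at most one generic point. So
\begin{equation}\label{eq:noZ}
\mu_x(yZ)=0\quad\text{for $\mu$-a.e.\ }(y,x).
\end{equation}
By Lemma \ref{lem:cusp}, $\mu$ is not cuspidal. By Proposition \ref{prop:thin}, we can fix $n$ such that $Q_0=\cT_n\times\cR_n$ has $\mu_\psi(Q_0)>3/4$.

For a measurable set $Q\subset Q_0$ with $\mu_\psi(Q)\ge1/2$, write $Q_x$ for its fiber over $x$. For integers $j\ge0$ define
\[f_j(y,x)=\mu_x(Q_x\cap y\exp\cD_j),\qquad A_j=\{\omega\in Q:f_j(\omega)>f_{j+1}(\omega)\}.\]
Since $\exp\cD_j$ is a neighborhood of $e$, we have $f_j>0$ a.e.\ on $Q$.

\smallskip
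\noindent\textbf{Claim.} There is $\eps>0$, independent of $Q$, such that
\[\liminf_{N\to\infty}\frac1N\sum_{j<N}\mu_\psi(A_j)\ge2\eps.\]

Apply Corollary \ref{cor:iso} to the measure over $m$ with fibers $\mu_x\times\mu_x$. In view of \eqref{eq:noZ}, we get $\int_Qf_N\,d\mu_\psi\le e^{-c_0N}$ for large $N$. By Borel--Cantelli, at a.e.\ point of $Q$ we eventually have $f_N\le e^{-c_0N/2}$. Fatou's lemma gives
\begin{equation}\label{eq:dim}
\liminf_{N\to\infty}\frac1N\sum_{j<N}\int_Q\log\frac{f_j}{f_{j+1}}\,d\mu_\psi\ge\frac{c_0}4.
\end{equation}

We next show that this sum cannot be carried by a sparse set of scales. The set $\Ad(a_{-j})\cD_j$ is the ball of radius $e^{-\kappa j}$, while $\Ad(a_{-j})\cD_{j+1}$ contains the ball of radius $e^{-\kappa j-2\kappa}$. Hence there is $C_1$, independent of $j$, such that $\exp\cD_j$ is covered by $C_1$ Borel sets $S$ with $S^{-1}S\subset\exp\cD_{j+1}$. If $y\in y'S$, then $f_{j+1}(y,x)\ge\mu_x(Q_x\cap y'S)$. By Fubini's theorem and the symmetry of $\cD_j$,
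\[\int_{Q_x}\frac{f_j}{f_{j+1}}\,d\mu_x=\int_{Q_x}\int_{Q_x\cap y'\exp\cD_j}\frac{d\mu_x(y)}{f_{j+1}(y,x)}\,d\mu_x(y')\le C_1.\]
Using $\log r\le\sqrt r$ and the Cauchy--Schwarz inequality, we obtain
\[\int_Q\log\frac{f_j}{f_{j+1}}\,d\mu_\psi\le\big(C_1\mu_\psi(A_j)\big)^{1/2}.\]
Together with \eqref{eq:dim} and concavity of the square root, this proves the claim with $\eps=c_0^2/(32C_1)$.

\smallskip
Take $\eta$ from Lemma \ref{lem:good} for this $\eps$. By Lemma \ref{lem:erg}(1), there is a compact set $Q_1$ of generic points, of nearly full $\mu_\psi$-measure, such that
\[Q=\{\omega\in Q_0:\cM\mathbf 1_{X\setminus Q_1}(\omega)\le\eta/3\}\]
has $\mu_\psi(Q)\ge1/2$. Lemma \ref{lem:good} gives
\[\limsup_{N\to\infty}\frac1N\sum_{j<N}m_\psi\{x:j\text{ is not $\eta$-good for }x\}\le\eps.\]
Comparing with the claim, we see that for infinitely many $j$ there is $(y,x)\in A_j$ with $j$ being $\eta$-good for $x$. By the definition of $A_j$, there is $\zeta\in\cD_j\setminus\cD_{j+1}$ with $(y\exp\zeta,x)\in Q$. Note that $e^{-2\kappa}\le\|\zeta\|_j\le1$.

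By \eqref{eq:shear}, some coordinate $p(u)$ of $(\Ad(u^{-1})\zeta)_\kappa$ satisfies $\|p\|_{B(e^j)}\gg1$. The inequality $|p(u)|\ge\eta\|p\|_{B(e^j)}$ holds on a $\sigma_x$-proportion at least $\eta$ of $B(e^j)$. The orbits of $(y,x)$ and $(y\exp\zeta,x)$ each lie outside $Q_1$ for a proportion at most $\eta/3$. So there is $u\in B(e^j)$ such that $\zeta'=\Ad(u^{-1})\zeta$ satisfies
\[(yu,xu)\in Q_1,\qquad(yu\exp\zeta',xu)\in Q_1,\qquad|\zeta'_\kappa|\gg\eta,\qquad\|\zeta'\|_j\ll1.\]

Let $j\to\infty$ along a subsequence. The last bound shows that $\zeta'_\kappa$ stays bounded and that the other components of $\zeta'$ tend to zero. By compactness we obtain $\omega\in Q_1$ and $z\in Z\setminus\{e\}$ with $\omega\cdot(z,e)\in Q_1$. By \eqref{eq:generic}, $\mu$ is invariant under $(z,e)$, contrary to the hypothesis.
\end{proof}

\subsection{Divergence cannot be omitted}\label{ss:example}

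A nontrivial normal subgroup of a cocompact lattice satisfies the stabilizer condition of Definition \ref{def:szd} at every point, by the proof of Proposition \ref{prop:examples}. Its Haar measure is the measure \eqref{eq:BR} attached to Lebesgue measure on the boundary. So in the next example only divergence is missing.

\begin{proposition}
There are a $\Z^3$-cover $\Gamma_0\bs\HH^2$ of a closed hyperbolic surface and a Fuchsian group $\Gamma$, not commensurable with any conjugate of $\Gamma_0$, whose horocycle flows with Haar measure are ergodic and measurably isomorphic.
\end{proposition}
\begin{proof}
Take a surface of genus four and a $\Z^3$-cover $S_0=\Gamma_0\bs\HH^2$ to which one handle lifts homeomorphically. The horocycle flow of $S_0$ is ergodic \cite{BL}, and its radial limit set is Lebesgue null \cite{Re}. Let $c$ and $c'$ be simple closed geodesics in a lifted handle that cross once. Twisting by $\tau$ along $c$ alone gives a complete surface $S_\tau=\Gamma_\tau\bs\HH^2$.

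The surface $S_\tau\setminus c$ is connected and does not depend on $\tau$. So we can normalize the groups $\Gamma_\tau$ in such a way that one component of its preimage in $\HH^2$ is independent of $\tau$, together with its stabilizer $\Gamma'$. Let $E\subset\partial\HH^2$ be the ideal boundary of this component. For $\gamma\in\Gamma_\tau\setminus\Gamma'$, the set $E\cap\gamma E$ has at most two points.

If the radial limit set of $\Gamma_\tau$ is null, almost every ray in $S_\tau$ eventually avoids $c$, and so $\Gamma_\tau E$ is conull. This holds for $\tau=0$, so $E$ has positive measure. For any $\tau$, the invariant set $\bigcup_{\gamma\in\Gamma_\tau}\gamma E\times\gamma E$ is then neither null nor conull. By the Hopf--Tsuji--Sullivan theorem, the radial limit set of $\Gamma_\tau$ is null.

It follows that for every $\tau$ the natural map
\[\Gamma'\bs\{g:g^+\in E\}\longrightarrow\Gamma_\tau\bs G\]
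is a bijection up to null sets. It preserves Haar measure and commutes with $U$. Hence the horocycle flows of all the surfaces $S_\tau$ are isomorphic.

The length of the geodesic homotopic to $c'$ in $S_\tau$ is a continuous unbounded function of $\tau$. Choose $\tau$ so that this length is not a rational multiple of any closed geodesic length of $S_0$, and take $\Gamma=\Gamma_\tau$.
\end{proof}

The graph of this isomorphism is an ergodic joining that is not a finite cover self-joining. In particular, the classification in \cite{Pa} does not extend to $\Z^3$-covers.

\end{document}
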